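# The Loxton–van der Poorten conjecture in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rings of Mahler series in pairwise multiplicatively independent bases are linearly disjoint over the rational functions, for every coefficient field and any number of variables. In particular, both parts of the Loxton–van der Poorten conjecture extend to characteristic $p$. The only exception, needed in the second part, is that of algebraic series whose base is a power of $p$. The main step is a matrix version of an argument of Borisov, Nathanson and Wang on quantum integers.

## 1. Introduction

Let $K$ be a field of characteristic $p\ge0$. Write $x=(x_1,\dots,x_d)$ and $x^a=(x_1^a,\dots,x_d^a)$. For an integer $a\ge2$, an element $f\in\operatorname{Frac}K[[x]]$ is *$a$-Mahler* if
$$c_0(x)f(x)+c_1(x)f(x^a)+\dots+c_n(x)f(x^{a^n})=0$$
for some $c_i\in K[x]$, not all zero. These elements form a $K(x)$-algebra $\mathcal M_a$.

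Let $a,b$ be multiplicatively independent. For $d=1$ and $K=\overline{\mathbb Q}$, Loxton and van der Poorten conjectured in the 1980s that:

1. a series that is both $a$-Mahler and $b$-Mahler is rational;
2. an irrational $a$-Mahler series and an irrational $b$-Mahler series are algebraically independent over $K(x)$.

### Previous results

In characteristic zero and one variable, the problem is solved. Adamczewski and Bell [AB] proved (1). Schäfke and Singer [SS] reproved it by showing that compatible pairs of Mahler systems are equivalent to constant ones; see also [dSG]. Adamczewski, Dreyfus, Hardouin and Wibmer [ADHW] proved (2). Adamczewski and Faverjon extended (2) to any number of bases [AF2], and recently obtained linear disjointness over $\overline{\mathbb Q}(x)$ [AF3, Cor. 1.4].

In several variables over $\overline{\mathbb Q}$, there is an independence theorem for regular singular equations [AF1, Thm. 5.6]. There are also the general theorems on values in [AF2] and Brechler's rational–transcendental dichotomy [Br].

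These proofs rely on complex analysis or on the arithmetic of number fields. In characteristic $p$, statement (1) is known for automatic sequences by Cobham's theorem [Co], extended to several variables by Semenov [Se]. Bell [Be] proved it for regular sequences. These are proper subclasses of the Mahler series, even over finite fields. Fernandes [Fe, Thm. 1.4] proved that one-variable $a$-Mahler functions over function fields are rational or transcendental when $p\nmid a$. To my knowledge, both (1) and (2) have remained open in characteristic $p$.

### New results

When $p=0$, no base counts as a power of $p$.

**Theorem A.** *Let $K$ be any field, let $d\ge1$, and let $a_1,\dots,a_r\ge2$ be pairwise multiplicatively independent. Then the multiplication map*
$$\mathcal M_{a_1}\otimes_{K(x)}\cdots\otimes_{K(x)}\mathcal M_{a_r}\longrightarrow\operatorname{Frac}K[[x]]$$
*is injective.*

**Theorem B.** *If $a$ is not a power of $p$, then $\operatorname{Frac}\mathcal M_a$ is a regular extension of $K(x)$. In particular, every $a$-Mahler series is rational or transcendental.*

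The algebraic series $\sum_jx_1^{p^j}$ shows that this hypothesis is necessary. Theorem B also removes the regularity hypothesis from Fernandes's lifting theorem [Fe, Thm. 1.2] for every base that is not a power of $p$.

The two theorems immediately give the following.

**Corollary.** *If $a,b$ are multiplicatively independent, then $\mathcal M_a\cap\mathcal M_b=K(x)$. With $a_1,\dots,a_r$ as above, let $f_i\in\mathcal M_{a_i}\setminus K(x)$, and assume that $f_i$ is transcendental if $a_i$ is a power of $p$. Then $f_1,\dots,f_r$ are algebraically independent over $K(x)$.*

The underlying structure theorem is the following.

**Theorem C.** *Let $K$ be algebraically closed and let $a,b\ge2$ be multiplicatively independent. Suppose that $A,B\in\mathrm{GL}_n(K(x))$ satisfy*
$$A(x)B(x^a)=B(x)A(x^b).\tag{1.1}$$
*Then there are $N\ge1$ and $Q\in\mathrm{GL}_n(K(x^{1/N}))$ such that $Q(x)^{-1}A(x)Q(x^a)$ and $Q(x)^{-1}B(x)Q(x^b)$ are constant.*

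The main novelty is positive characteristic, where the theorems are new already for $d=1$ and two bases. In characteristic zero they recover the one-variable results on functions cited above. For $d>1$ they overlap with [AF1, AF2, Br], which also treat more general monomial substitutions. Our proof uses neither Cobham's theorem nor transcendence theory.

### Method

For $n=d=1$, equation (1.1) is the commutation relation for quantum integers studied by Borisov, Nathanson and Wang [BNW]. They push a zero forward by one base and pull it back by the other, work modulo roots of unity, and use the finiteness of the set of zeros.

Section 3 does this for matrices. Orders of vanishing are replaced by lattices. We work modulo roots of unity of $\ell$-power order for a single prime $\ell\ne p$, which avoids all difficulties with inseparability.

Several other ideas are borrowed. The passage from local to global forms follows the plan of [SS, dSG], and the change of bases in Section 4 comes from [AB]. Lemma 2(i) extends a theorem of Roques [Roq]. Section 5 adapts the torsor argument of Picard–Vessiot theory [vdPS]. Deducing independence from a theorem on compatible systems is the strategy of [ADHW], although our deduction is different.

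## 2. Local theory

Until the end of Section 6, $K$ is algebraically closed. Put
$$k=k_d=\bigcup_NK(x^{1/N}),\qquad L_0=K,\qquad L_j=L_{j-1}((x_j^{\mathbb Q})),\qquad L=L_d.$$
Here $\kappa((t^{\mathbb Q}))$ is the field of Hahn series, that is, series whose support is a well-ordered subset of $\mathbb Q$. The field $k\subset L$ is perfect.

The substitutions $\sigma_a:x\mapsto x^a$ are commuting automorphisms of $k$ and $L$. Let $R_a$ be the set of $f\in L$ whose iterates $\sigma_a^jf$, $j\ge0$, span a finite-dimensional $k$-space. It is a $k$-algebra, and $\sigma_bR_a=R_a$ for all $b$.

A *$\sigma$-module* over a field with an automorphism $\sigma$ is a finite-dimensional vector space with a bijective $\sigma$-semilinear map, usually also written $\sigma$. In a basis the map is $y\mapsto A\sigma(y)$, and a change of basis replaces $A$ by $Q^{-1}A\sigma(Q)$. A *$(\sigma,\tau)$-module* has two such maps, which commute. For a stable subfield $\kappa$, a *$\kappa$-form* of a module is a stable $\kappa$-subspace spanned by a basis of the module.

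Let $\kappa$ be any field with an automorphism $\sigma$. Let $\mathcal F$ be either of the fields
$$\mathcal H=\kappa((t^{\mathbb Q})),\qquad \mathcal P=\bigcup_N\kappa((t^{1/N})),$$
with valuation $v$. Extend $\sigma$ termwise by $t^\gamma\mapsto t^{a\gamma}$, where $a\ge2$. For a $\sigma$-module $M$ over $\mathcal F$, let $M^{\rm fin}$ be the union of its finite-dimensional stable $\kappa$-subspaces.

**Lemma 1.**

(i) *If $W$ is a $\kappa$-form of $M$, then $W=M^{\rm fin}$.*

(ii) *If $M\ne0$, then $M^{\rm fin}\ne0$.*

(iii) *The map $\mathcal F\otimes_\kappa M^{\rm fin}\to M$ is injective.*

*Proof.* (i) View elements of $M$ as series with coefficients in $W$. Take a finite-dimensional stable $\kappa$-subspace and delete the constant terms of its elements. The result $U$ is again such a subspace. The valuations of its nonzero elements form a finite subset of $\mathbb Q\setminus\{0\}$ stable under multiplication by $a$. Hence $U=0$.

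(ii) Take $m\ne0$ and a relation $\sigma^nm=\sum_{i<n}c_i\sigma^im$ with $n$ minimal. Not all $c_i$ vanish. Replacing $m$ by $t^\gamma m$ multiplies $c_i$ by $t^{\gamma(a^n-a^i)}$, so we may assume $\min_iv(c_i)=0$.

On the span of $m,\dots,\sigma^{n-1}m$, the operator is $\Phi(y)=A\sigma(y)$ with $A$ a companion matrix. Write $A=A_0+A_+$, with $A_0$ over $\kappa$ and $v(A_+)\ge\varepsilon>0$. The map $\varphi(y)=A_0\sigma(y)$ on $\kappa^n$ satisfies $\varphi^n(e_1)\ne0$. Thus $W=\varphi^n(\kappa^n)$ is nonzero, and $\varphi$ is bijective on $W$.

For $w\in W$, put
$$s(w)=\lim_{j\to\infty}\Phi^j(\varphi^{-j}w).$$
The $j$-th consecutive difference has valuation at least $a^j\varepsilon$, so the limit exists. If $\mathcal F=\mathcal P$, all terms lie over one field $\kappa((t^{1/N}))$, and so does the limit. The map $s$ is $\kappa$-linear, $v(s(w)-w)>0$, and $\Phi s=s\varphi$. Therefore $0\ne s(W)\subset M^{\rm fin}$.

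(iii) Let $W\subset M$ be a finite-dimensional stable $\kappa$-subspace. The kernel of $\mathcal F\otimes_\kappa W\to M$ is a $\sigma$-module. If it were nonzero, it would meet $W$ nontrivially by (ii) and (i). This is impossible. ∎

**Lemma 2.**

(i) *Every $\sigma$-module over $\mathcal H$ has a $\kappa$-form.*

(ii) *Let $\tau$ be an automorphism of $\kappa$ commuting with $\sigma$. Extend it by $t^\gamma\mapsto t^{b\gamma}$, where $a,b\ge2$ are multiplicatively independent. Then every $(\sigma,\tau)$-module over $\mathcal P$ has a $\kappa$-form.*

*Proof.* (i) Apply induction on the dimension to $M/\mathcal HM^{\rm fin}$. By Lemma 1, we obtain a basis in which $\sigma$ has matrix
$$\begin{pmatrix}C&U\\0&C'\end{pmatrix},$$
with $C,C'$ invertible over $\kappa$. The change of basis $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$ replaces $U$ by $U+C\sigma(Y)-YC'$.

Put $J(Y)=C\sigma(Y)C'^{-1}$. Split $UC'^{-1}=V_-+V_0+V_+$ according to the sign of the exponents, and take
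$$Y=\sum_{j\ge0}J^jV_+-\sum_{j\ge1}J^{-j}V_-.$$
The first sum converges. The second is a Hahn series: its exponents are negative, and for each $\delta>0$ only finitely many terms have exponents below $-\delta$. Since $JY-Y=-V_+-V_-$, the new off-diagonal block is the constant matrix $V_0C'$.

(ii) The space $M^{\rm fin}$ is $\tau$-stable. The same induction therefore makes both matrices block triangular over $\mathcal P$, with constant diagonal blocks $C,C'$ for $\sigma$ and $D,D'$ for $\tau$.

Choose $Y$ over $\mathcal H$ as in (i). The new basis spans $(\mathcal H\otimes M)^{\rm fin}$ over $\kappa$, so the new matrix of $\tau$ is constant too. Hence, for some $N$, both
$$C\sigma(Y)-YC'\quad\text{and}\quad D\tau(Y)-YD'$$
have exponents in $\frac1N\mathbb Z$. If $I$ is the support of $Y$, it follows that
$$\gamma\in I\iff\gamma/a\in I\iff\gamma/b\in I\qquad(\gamma\notin\tfrac1N\mathbb Z).$$

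Suppose that $I$ contains some $\gamma\notin\frac1N\mathbb Z$. Dividing by a power of $a$, we may assume $0<|\gamma|<1/N$. Then $I$ contains every number $\gamma a^ib^j$, with $i,j\in\mathbb Z$, of absolute value below $1/N$: perform the divisions first and then the multiplications. These numbers are dense in an interval, which contradicts well-ordering. So $Y$ has entries in $\mathcal P$. ∎

Now take $\sigma=\sigma_a$ on $L$. Call a vector *$K$-finite* if it lies in a finite-dimensional $\sigma$-stable $K$-subspace.

**Lemma 3.** *Every $\sigma_a$-module over $L$ has exactly one $K$-form, namely its set of $K$-finite vectors. In particular, the $K$-finite elements of $L$ are the constants.*

*Proof.* For existence, apply Lemma 2(i) $d$ times. Let $W$ be a $K$-form and $U$ a finite-dimensional stable $K$-subspace. Lemma 1(i), applied to $L_{d-1}U$, gives $U\subset L_{d-1}\otimes_KW$. Repeating this gives $U\subset W$. ∎

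## 3. Removing singularities on the torus

Call a pair $(\sigma,\tau)$ *admissible* if $\sigma=\sigma_a$ and $\tau=\rho\sigma_b$, where:

- $\rho$ is an automorphism of $K$, acting on coefficients;
- $a,b\ge2$, and some prime $\ell\ne p$ divides $a$ but not $b$.

We allow $\rho$ so that $\tau$ can be the Frobenius map. Fix an admissible pair and such a prime $\ell$.

Let $O=K[x_1^{\pm1},\dots,x_d^{\pm1}]$ and $T=(K^\times)^d$. For a prime divisor $D$ of $T$, let $O_D$ be its local ring, $v_D$ its valuation, and $\pi_D\in O$ its equation. For $\zeta\in T$, put $\theta_\zeta f(x)=f(\zeta x)$.

Each $\phi\in\{\sigma,\tau,\theta_\zeta\}$ is a finite injective endomorphism of $O$. Contraction of prime ideals along $\phi$ gives a surjective, finite-to-one map $D\mapsto\phi_*D$ on prime divisors. These three maps are induced, respectively, by the maps of points
$$\alpha(z)=z^a,\qquad\beta(z)=\rho^{-1}(z^b),\qquad z\mapsto\zeta z.$$
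We write them as $\alpha D$, $\beta D$ and $\zeta D$.

A *family* $E$ assigns an $O_D$-lattice $E_D\subset K(x)^n$ to every prime divisor $D$. The standard family is $E^0_D=O_D^n$. A map $\Gamma(y)=G\phi(y)$, with $G\in\mathrm{GL}_n(K(x))$, acts on families by
$$(\Gamma E)_D=O_D\cdot\Gamma(E_{\phi_*D}).$$
This action respects composition.

Let $\delta_D(E,E')$ be the least $m\ge0$ such that $\pi_D^mE_D\subset E'_D$ and $\pi_D^mE'_D\subset E_D$. Applying $\phi$ to a transition matrix between the lattices gives
$$\delta_D(\Gamma E,\Gamma E')=e\,\delta_{\phi_*D}(E,E'),\qquad e=v_D\bigl(\phi(\pi_{\phi_*D})\bigr)\ge1.\tag{3.1}$$

**Proposition 4.** *Let $A,B\in\mathrm{GL}_n(K(x))$, and suppose that $\Phi(y)=A\sigma(y)$ and $\Psi(y)=B\tau(y)$ commute. Then there is a family $E$ with $\Phi E=\Psi E=E$ and $E_D=E_D^0$ for all but finitely many $D$.*

*Proof.* Let $S$ be the finite set of divisors at which $\Phi E^0$ or $\Psi E^0$ differs from $E^0$. Put
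$$S^+=\bigcup_{j\ge0}\beta^jS,\qquad H_i=\{\zeta\in T:\zeta^{\ell^i}=1\},\qquad H=\bigcup_iH_i.$$
Since $\ell\ne p$, the group $H$ is Zariski dense in $T$. Hence every $H$-orbit of prime divisors is infinite. Since $\ell\nmid b$, the elements $\zeta$, $\zeta^b$ and $\beta\zeta$ generate the same cyclic group for each $\zeta\in H$.

**Step 1: an action of $H$.** Let $A_i$ be the matrix of $\Phi^i$. For $\zeta\in H_i$, define
$$\Theta_\zeta(y)=A_i\theta_\zeta(A_i^{-1}y).$$
This is the unique $\theta_\zeta$-semilinear map fixing the spanning set $\Phi^i(K(x)^n)$ pointwise. These sets decrease with $i$. So $\Theta_\zeta$ does not depend on $i$, and $\Theta_{\zeta\eta}=\Theta_\zeta\Theta_\eta$. Moreover,
$$\Theta_\zeta\Phi=\Phi\Theta_{\alpha\zeta},\qquad\Theta_\zeta\Psi=\Psi\Theta_{\beta\zeta}.\tag{3.2}$$
Indeed, the two sides of each identity are semilinear for the same endomorphism. They agree on $\Phi^i(K(x)^n)$, because $\Phi$ and $\Psi$ map this set into itself.

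**Step 2: if $\zeta\in H$ and $D,\zeta D\notin S^+$, then $(\Theta_\zeta E^0)_D=E^0_D$.** Consider the finite product
$$g_\zeta=\prod_{D:\ D,\,\zeta D\notin S^+}\pi_D^{\,\delta_D(\Theta_\zeta E^0,E^0)}\in O.$$
We claim that $\tau(g_{\beta\zeta})$ divides $g_\zeta$.

Suppose $v_D(\tau(g_{\beta\zeta}))>0$. Then $\beta D$ and $\beta(\zeta D)$ are outside $S^+$, and hence so are $D$ and $\zeta D$. By the definition of $S$ and by (3.2),
$$E_D^0=(\Psi E^0)_D,\qquad(\Theta_\zeta E^0)_D=(\Theta_\zeta\Psi E^0)_D=(\Psi\Theta_{\beta\zeta}E^0)_D.$$
Now (3.1) gives $v_D(g_\zeta)=v_D(\tau(g_{\beta\zeta}))$, which proves the claim.

Choose $j\ge1$ with $\beta^j\zeta=\zeta$. Iterating the claim shows that $\tau^j(g_\zeta)$ divides $g_\zeta$. But $\tau^j$ multiplies the difference between the largest and smallest exponent of each variable by $b^j>1$. So $g_\zeta$ is a scalar times a monomial. It is therefore a unit, as required.

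**Step 3: $S^+$ meets each $H$-orbit in a finite set, and there is an $i\ge1$ such that $S^+$ contains no $H_i$-orbit.**

Suppose that $\beta^{j+u}D=\zeta\beta^jD$ with $u\ge1$ and $\zeta\in H$. Then the finite set
$$\{\eta\beta^mD:\eta\in\langle\zeta\rangle,\ j\le m<j+u\}$$
is $\beta$-stable. Thus a forward $\beta$-orbit either is finite or meets each $H$-orbit at most once. Since $S$ is finite, there is a constant $c$ such that $S^+$ meets every $H$-orbit in at most $c$ elements.

Next, the stabilizer of $\beta D$ in $H$ is contained in that of $D$. To see this, suppose that $\beta\zeta$ fixes $\beta D$, with $\zeta\in H$. Then $\zeta D\subset\bigcup_{\epsilon^b=1}\epsilon D$, so $\zeta D=\epsilon D$ for some $\epsilon$ with $\epsilon^b=1$. Hence $\zeta^b$ fixes $D$, and therefore so does $\beta\zeta$.

Choose $i$ so that the $H_i$-orbit of each $D\in S$ has more than $c$ elements. By the inclusion of stabilizers, the same holds for each $D\in S^+$. This proves Step 3.

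**Step 4: construction of $E$.** Given $D$, choose $\zeta\in H$ with $\zeta D\notin S^+$ and set
$$E_D=(\Theta_\zeta E^0)_D.$$
By Step 2, this does not depend on $\zeta$. The family $E$ is $H$-invariant and agrees with $E^0$ outside $S^+$.

By (3.2), the family $\Phi E$ is also $H$-invariant. It agrees with $E$ at every $D$ such that $D,\alpha D\notin S^+$. Each $H$-orbit contains such a $D$, by Step 3: the orbit is infinite, and $\alpha$ maps it finite-to-one into a single $H$-orbit. Two $H$-invariant families that agree at one divisor agree on its whole orbit. Hence $\Phi E=E$. The same argument with $\beta$ gives $\Psi E=E$.

**Step 5: finiteness.** Let $\Sigma\subset S^+$ be the set where $E$ and $E^0$ differ. By (3.1),
$$D\in\Sigma\iff\alpha D\in\Sigma\qquad(D\notin S).\tag{3.3}$$
Let $D\in\Sigma$, and take $i$ from Step 3. Choose $D'$ with $\alpha^iD'=D$. Since $\ell\mid a$, translating $D'$ by $H_i$ preserves this equation. So we may assume $D'\notin S^+$, and hence $D'\notin\Sigma$.

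By (3.3), one of $D',\alpha D',\dots,\alpha^{i-1}D'$ lies in $S$. Therefore $\Sigma\subset\alpha S\cup\dots\cup\alpha^iS$, which is finite. ∎

## 4. The structure theorem

**Theorem 5.** *If $(\sigma,\tau)$ is admissible, every $(\sigma,\tau)$-module over $k$ has a $K$-form. The same holds for $(\sigma_a,\sigma_b)$ whenever $a,b\ge2$ are multiplicatively independent.*

The second statement contains Theorem C.

*Proof.* First let the pair be admissible. We use induction on $d$, the case $d=0$ being trivial. Write the operators as $\Phi(y)=A\sigma(y)$ and $\Psi(y)=B\tau(y)$. After renaming $x^{1/N}$ as $x$, we may assume that $A,B$ have entries in $K(x)$.

Put $t=x_d$, $\kappa_0=K(x_1,\dots,x_{d-1})$ and $\kappa=k_{d-1}$. The principal ideal domain $\kappa_0[t^{\pm1}]$ is a localization of $O$ stable under $\sigma$ and $\tau$. At its maximal ideals, the lattices of Proposition 4 are the localizations of a free module of rank $n$. In a basis of that module,
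$$A,B\in\mathrm{GL}_n(\kappa_0[t^{\pm1}]).$$

Apply Lemma 2(ii) at $t=0$ and at $t=\infty$. After renaming a root of $t$ as $t$, we obtain lattices $\Lambda_0\subset\kappa((t))^n$ and $\Lambda_\infty\subset\kappa((t^{-1}))^n$ generated by $\kappa$-forms. Put $\Lambda=\kappa[t^{\pm1}]^n$. For each of $\Lambda,\Lambda_0,\Lambda_\infty$, the maps $\Phi$ and $\Psi$ take bases to bases.

These three modules define a vector bundle on $\mathbb P^1_\kappa$. The Birkhoff–Grothendieck splitting theorem holds over every field [HM]. It gives a common basis $e_1,\dots,e_n$ of $\Lambda$ and $\Lambda_0$, and integers $m_j$, such that the vectors $t^{m_j}e_j$ form a basis of $\Lambda_\infty$. The multiset $\{m_j\}$ is unique.

The vectors $\Phi e_j$ form another such basis, with integers $am_j$. Hence all $m_j$ vanish, and
$$\Lambda\cap\Lambda_0\cap\Lambda_\infty=\bigoplus_j\kappa e_j.$$
This space is stable under $\Phi$ and $\Psi$, so it is a $\kappa$-form. By induction it has a $K$-form.

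Now let $a,b$ be any multiplicatively independent pair. The ratios $v_q(b)/v_q(a)\in[0,\infty]$, for primes $q\mid ab$, are not all equal. So their minimum and maximum are attained at different primes. Exchanging $a$ and $b$ if necessary, we may assume that the minimum is attained at a prime $\ell\ne p$. Then $\ell\mid a$, and
$$b'=b^{v_\ell(a)}a^{-v_\ell(b)}$$
is an integer greater than $1$ and prime to $\ell$.

The admissible case, applied to $\Phi$ and $\Psi^{v_\ell(a)}\Phi^{-v_\ell(b)}$, gives a $K$-form stable under $\Phi$. By Lemma 3 it is the set of vectors that are $K$-finite for $\Phi$. It is therefore also stable under $\Psi$. ∎

**Proposition 6.** *If $a$ is not a power of $p$, every element of $R_a$ that is algebraic over $k$ lies in $k$.*

*Proof.* Write $\sigma=\sigma_a$. The iterates of such an element generate a finite extension $k'\subset L$ of $k$ with $\sigma k'=k'$.

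Suppose $p>0$. The Frobenius map $\tau(y)=y^p$ is bijective on $k'$ and commutes with $\sigma$. On $k$ it equals $\rho\sigma_p$, where $\rho$ is the Frobenius of $K$. Since $a$ has a prime factor other than $p$, the pair $(\sigma,\tau)$ is admissible. By Theorem 5, the module $k'$ has a $K$-form. By Lemma 3, this form is contained in $K$. Thus $k'=k$.

Suppose $p=0$, and write $k'=k(g)=k(\sigma g)$. After renaming $x^{1/N}$ as $x$, the minimal polynomial of $g$ over $k$ has coefficients in $K(x)$, and $K(x,g)=K(x,\sigma g)$. The normalization of $T$ in this field is then isomorphic to its pullback by the étale map $\alpha$.

Its finite set of branch divisors thus equals its own preimage under $\alpha$. This set is stable under translation by the Zariski dense group $\bigcup_j\ker\alpha^j$, so it is empty. By purity of the branch locus, the cover is étale. In characteristic zero, every connected finite étale cover of $T$ is dominated by some map $z\mapsto z^N$. So the minimal polynomial of $g$ has a root in $k$, and $k'=k$. ∎

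## 5. The geometry of $R_a$

Fix $a$ and write $\sigma=\sigma_a$. A *frame* for the base $a$ is a matrix $F\in\mathrm{GL}_n(L)$ such that
$$\sigma(F)=AFC\quad\text{for some }A\in\mathrm{GL}_n(k),\ C\in\mathrm{GL}_n(K).$$
Put $P_F=k[F,\det F^{-1}]$ and $X_F=\operatorname{Spec}P_F\subset\mathrm{GL}_{n,k}$. Then $P_F$ is a $\sigma$-stable subalgebra of $R_a$. Block sums $F\oplus F'$ of frames are frames, and so are the matrices $\sigma_b(F)$.

**Proposition 7.** *Every finite subset of $R_a$ lies in some $P_F$. Each $X_F$ is smooth, and $X_F(\bar k)$ is a left coset of a closed subgroup of $\mathrm{GL}_n(\bar k)$. If $a$ is not a power of $p$, then $X_F$ is geometrically integral.*

*Proof.* A finite subset of $R_a$ lies in a finite-dimensional stable $k$-subspace. A basis of this subspace, written as a column $f$, satisfies $\sigma f=Af$ with $A\in\mathrm{GL}_n(k)$. Apply Lemma 3 to the operator $y\mapsto A^{-1}\sigma(y)$ on $L^n$. A basis of its $K$-form gives the columns of a frame $F$. Since $f$ is fixed by the operator, $f\in FK^n$. This proves the first assertion.

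Now let $F$ be any frame, and write $P=P_F$ and $X=X_F$. Set
$$Z=(F^{-1}\otimes1)(1\otimes F),\qquad\mathcal A=K[Z,\det Z^{-1}]\subset P\otimes_kP.$$
Since $\sigma Z=C^{-1}ZC$, every element of $\mathcal A$ is $K$-finite. The space $L\otimes_kP$ is a directed union of $\sigma$-modules over $L$. So Lemma 3 shows that $L\otimes_K\mathcal A\to L\otimes_kP$ is injective. Hence
$$P\otimes_K\mathcal A\longrightarrow P\otimes_kP$$
is injective. It is surjective because $1\otimes F=(F\otimes1)Z$.

Let $G\subset\mathrm{GL}_n(\bar k)$ be the set of $\bar k$-points of $\operatorname{Spec}\mathcal A$. The isomorphism shows that $Y^{-1}X(\bar k)=G$ for every $Y\in X(\bar k)$. Thus $1\in G$. Replacing $Y$ by $Yg$ gives $g^{-1}G=G$ for every $g\in G$. So $G$ is a closed subgroup. As $k$ is perfect, $X_{\bar k}$ is reduced, and being a coset it is smooth.

In particular, $P$ is normal, so it contains the algebraic closure of $k$ in $\operatorname{Frac}P$. If $a$ is not a power of $p$, this closure is $k$ by Proposition 6. Since $k$ is perfect, $X$ is then geometrically integral. ∎

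We use two classical facts about a connected linear algebraic group $G$ over an algebraically closed field. Its Picard group is finite [FI], and every invertible regular function on $G$ is a scalar multiple of a character [Ros].

Let $P=P_{F_1}\otimes_k\dots\otimes_kP_{F_s}$, where the $F_i$ are frames for bases that are not powers of $p$. By Proposition 7, $\operatorname{Spec}P$ becomes isomorphic over $\bar k$ to a product of connected groups. So $P$ is a smooth domain, and it has the following properties.

**(G1)** *The divisor class group of $P$ is torsion.* A power of any line bundle becomes trivial over a finite extension of $k$. Taking norms shows that a further power is trivial over $k$.

**(G2)** *Every unit of $P$ has the form $\lambda_1\otimes\dots\otimes\lambda_s$ with $\lambda_i\in P_{F_i}^\times$.* This holds over $\bar k$, since a character of a product is a product of characters. Being a pure tensor and being a unit both descend to $k$.

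**(G3)** *If $F_i$ has base $a$ and $\lambda\in P_{F_i}^\times$, then $\sigma_a^e\lambda\in k^\times\lambda$ for some $e\ge1$.* By independence of characters, units that are distinct modulo $k^\times$ are linearly independent over $k$. But the units $\sigma_a^j\lambda$ span a finite-dimensional space.

**(G4)** *Let $P'=\bigotimes_iP_{F_i\oplus F_i'}$, where $F_i'$ is a frame for the same base as $F_i$. Under $\operatorname{Spec}P'\to\operatorname{Spec}P$, closed sets of codimension at least two have preimages of codimension at least two.* Over $\bar k$ and after translation, this dominant map is a group homomorphism, given by projection onto diagonal blocks. So it is surjective, with fibres of constant dimension.

## 6. Linear disjointness

**Lemma 8.** *Let $\sigma=\sigma_a$ and $\tau=\sigma_b$, with $a,b$ multiplicatively independent. Let $M\subset L$ be a nonzero finite-dimensional $k$-subspace. Suppose that*
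$$\sigma M=M,\qquad\tau M=\lambda M,\qquad\sigma(\lambda)/\lambda\in k^\times$$
*for some $\lambda\in L^\times$. Then $\dim_kM=1$.*

*Proof.* The semilinear bijections $\sigma$ and $\lambda^{-1}\tau$ of $M$ commute up to a scalar in $k^\times$. Conjugation by them therefore makes $\operatorname{End}_k(M)$ a $(\sigma,\tau)$-module. By Theorem 5, it has a $K$-form $\mathcal E$.

Let $W$ be the $K$-form of the $\sigma$-module $L\otimes_kM$. Both $\mathcal E$ and $\operatorname{End}_K(W)$ are $K$-forms of the $\sigma$-module $\operatorname{End}_L(L\otimes_kM)$. By Lemma 3 they are equal.

The multiplication map $\iota:L\otimes_kM\to L$ commutes with $\sigma$, so $\iota(W)\subset K$. If $\dim M\ge2$, there is thus a nonzero $u\in\operatorname{End}_K(W)$ with $\iota u=0$. But $u\in\mathcal E$ preserves $M$, and $\iota$ is injective on $M$. Hence $u=0$, a contradiction. ∎

**Proposition 9.** *Let $a_1,\dots,a_s\ge2$ be integers that are not powers of $p$. Assume that multiplication embeds $R=R_{a_1}\otimes_k\dots\otimes_kR_{a_s}$ in $L$, and put $\Omega=\operatorname{Frac}R$. Let $\tau=\sigma_b$, with $b$ multiplicatively independent of each $a_i$. If $0\ne w\in\Omega^n$ satisfies*
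$$\tau(w)=\mu Bw,\qquad\mu\in\Omega^\times,\quad B\in\mathrm{GL}_n(k),$$
*then $w$ is proportional to a vector in $k^n$.*

*Proof.* After clearing denominators, the coordinates of $w$ lie in some $P=\bigotimes_iP_{F_i}$. Let $\Delta$ be the greatest common divisor of the divisors of its nonzero coordinates. By (G1), we have $m\Delta=\operatorname{div}(h)$ for some $m\ge1$ and $h\in P$. Put
$$z=h^{-1}w^{\otimes m}.$$
Its coordinates lie in $P$, and their common zero locus has codimension at least two. Also,
$$\tau(z)=\lambda B^{\otimes m}z\tag{6.1}$$
for some $\lambda\in\Omega^\times$.

The ring $P'=\bigotimes_iP_{F_i\oplus\tau F_i}$ contains both $P$ and $\tau P$, so $\lambda\in\operatorname{Frac}P'$. By (G4), neither $z$ nor $\tau z$ vanishes along a prime divisor of $\operatorname{Spec}P'$. Since $B$ is invertible over $k$, equation (6.1) shows that $\lambda$ has neither zeros nor poles. So $\lambda$ is a unit of $P'$. By (G2), we can write $\lambda=\lambda_1\cdots\lambda_s$ with $\lambda_i\in P_{F_i\oplus\tau F_i}^\times$.

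Let $U\subset R$ be the $k$-span of the coordinates of $z$. By (6.1), $\tau U=\lambda U$. Let $V_i\subset R_{a_i}$ be the smallest $k$-subspace such that
$$U\subset R_{a_1}\otimes\dots\otimes V_i\otimes\dots\otimes R_{a_s}.$$
Each $V_i$ is nonzero and finite-dimensional, and $U\subset\bigotimes_iV_i$. Both $\tau$ and multiplication by $\lambda$ act on $R$ factor by factor, through bijections. Minimality therefore gives
$$\tau V_i=\lambda_iV_i.$$

Fix $i$. By (G3), some power $\sigma=\sigma_{a_i}^e$ satisfies $\sigma\lambda_i\in k^\times\lambda_i$. The finite-dimensional space $M=\sum_{j\ge0}\sigma^jV_i$ then satisfies $\sigma M=M$ and $\tau M=\lambda_iM$. Lemma 8 gives $\dim V_i=1$.

It follows that $\dim U=1$, so $w^{\otimes m}$ is proportional to a vector over $k$. If, say, $w_1\ne0$, then $w_j/w_1=w_jw_1^{m-1}/w_1^m\in k$ for all $j$. ∎

**Theorem 10.** *If $a_1,\dots,a_r\ge2$ are pairwise multiplicatively independent, then $R_{a_1}\otimes_k\dots\otimes_kR_{a_r}\to L$ is injective.*

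*Proof.* We use induction on $r$, the case $r=1$ being trivial. At most one base is a power of $p$; if there is one, list it last. Then Proposition 9 applies to $a_1,\dots,a_{r-1}$ and $\tau=\sigma_{a_r}$. Let $\Omega$ be as there.

It suffices to show that $\Omega\otimes_kV\to L$ is injective for every finite-dimensional $\tau$-stable $k$-subspace $V\subset R_{a_r}$. The kernel $W$ is a $\tau$-stable $\Omega$-subspace. Suppose that it has dimension $e>0$. Then $\bigwedge^eW$ is a $\tau$-stable line in $\Omega\otimes_k\bigwedge^eV$.

By Proposition 9, this line is defined over $k$. So $W$ has Plücker coordinates in $k$, and it is spanned by $W\cap V$. But $W\cap V=0$, a contradiction. ∎

**Proof of Theorems A and B.** Let $K$ now be arbitrary, and form $k$, $L$ and $R_a$ over $\overline K$. Put $\mathcal L=K((x_1))\cdots((x_d))\subset L$. This field contains $\operatorname{Frac}K[[x]]$, and $\mathcal M_a\subset\mathcal L\cap R_a$.

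Let $(c_j)$ be a $K$-basis of $\overline K$. The elements $c_jx^\gamma$, with $\gamma\in(\mathbb Q\cap[0,1))^d$, span $k$ over $K(x)$. Comparing coefficients shows that they are linearly independent over $\mathcal L$. Thus $k$ and $\mathcal L$ are linearly disjoint over $K(x)$, and
$$\mathcal M_a\otimes_{K(x)}k\hookrightarrow R_a.$$

So a $K(x)$-basis of each $\mathcal M_{a_i}$ remains linearly independent over $k$. By Theorem 10, the products of elements of these bases are linearly independent over $k$, and hence over $K(x)$. This proves Theorem A.

If $a$ is not a power of $p$, then $R_a\otimes_k\bar k$ is a domain by Proposition 7. So is its subring $\mathcal M_a\otimes_{K(x)}\bar k$, and so is the localization $\operatorname{Frac}(\mathcal M_a)\otimes_{K(x)}\bar k$. Since $\bar k$ is an algebraic closure of $K(x)$, this proves Theorem B. ∎

## References

- [AB] B. Adamczewski, J. P. Bell, *A problem about Mahler functions*, Ann. Sc. Norm. Super. Pisa 17 (2017), 1301–1355.
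- [ADHW] B. Adamczewski, T. Dreyfus, C. Hardouin, M. Wibmer, *Algebraic independence and linear difference equations*, arXiv:2010.09266.
- [AF1] B. Adamczewski, C. Faverjon, *Mahler's method in several variables II*, arXiv:1809.04826.
- [AF2] B. Adamczewski, C. Faverjon, *Mahler's method in several variables and finite automata*, Ann. of Math.; arXiv:2012.08283.
- [AF3] B. Adamczewski, C. Faverjon, *Linear disjointness and values of Mahler M-functions*, arXiv:2611.12396.
- [Be] J. P. Bell, *A generalization of Cobham's theorem for regular sequences*, Sém. Lothar. Combin. 54A (2005/07).
- [BNW] A. Borisov, M. B. Nathanson, Y. Wang, *Quantum integers and cyclotomy*, J. Number Theory 109 (2004).
- [Br] E. Brechler, *Transcendence of multivariate Mahler functions and algebraic relations between their values*, arXiv:2607.24877.
- [Co] A. Cobham, *On the base-dependence of sets of numbers recognizable by finite automata*, Math. Systems Theory 3 (1969).
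- [dSG] E. de Shalit, J. Gutiérrez, *On the structure of certain Γ-difference modules*, arXiv:2012.12353.
- [Fe] G. Fernandes, *Regular extensions and algebraic relations between values of Mahler functions in positive characteristic*, Trans. Amer. Math. Soc. 372 (2019), 7111–7140. Numbering as in arXiv:1808.00719.
- [FI] R. Fossum, B. Iversen, *On Picard groups of algebraic fibre spaces*, J. Pure Appl. Algebra 3 (1973).
- [HM] M. Hazewinkel, C. Martin, *A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line*, J. Pure Appl. Algebra 25 (1982).
- [Roq] J. Roques, *On the local structure of Mahler systems*, Int. Math. Res. Not. (2021).
- [Ros] M. Rosenlicht, *Toroidal algebraic groups*, Proc. Amer. Math. Soc. 12 (1961).
- [Se] A. L. Semenov, *Presburgerness of predicates regular in two number systems*, Siberian Math. J. 18 (1977).
- [SS] R. Schäfke, M. F. Singer, *Consistent systems of linear differential and difference equations*, J. Eur. Math. Soc. 21 (2019).
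- [vdPS] M. van der Put, M. F. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666, Springer, 1997.
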